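\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Fp{{\mathbb F}_p}
\def\Gm{{\mathbb G}_m}
\def\Zhat{{\widehat{\Z}}}
\def\Bhat{{\widehat{B}}}
\def\Fhat{{\widehat{F}}}
\def\Phat{{\widehat{P}}}
\def\Ghat{{\widehat{\Gamma}}}
\def\GT{{\widehat{\mathrm{GT}}}}
\def\Qsol{{\Q^{\mathrm{sol}}}}
\def\cA{{\mathcal A}}
\def\cE{{\mathcal E}}
\def\cS{{\mathcal S}}
\def\cX{{\mathcal X}}
\def\Pminus{{\P^1-\{0,1,\infty\}}}

\newcommand\Out{\operatorname{Out}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\Conf{\operatorname{Conf}}
\newcommand\SL{\operatorname{SL}}
\newcommand\GL{\operatorname{GL}}

\newtheorem{bigtheorem}{Theorem}
\newtheorem{bigcorollary}[bigtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
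\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Grothendieck--Teichm\"uller Actions on Hyperplane Complements]
{Elliptic Arrangements and Grothendieck--Teichm\"uller Actions on the
Fundamental Groupoids of Hyperplane Complements}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section{Introduction}

Let $\GT$ be the profinite Grothendieck--Teichm\"uller group. We prove that it
acts on the \'etale fundamental groupoid of the complement of every arrangement
of hyperplanes defined over $\Q$, with all rational points as base points. The
action commutes with all linear maps and extends that of the absolute Galois
group $G_\Q$. A second argument extends it to arrangements and points defined
over any solvable number field.

The starting point is the outer action
$$
G_\Q \to \Out \pi_1(\Pminus).
$$
It is injective by Belyi's theorem \cite{belyi}. Drinfeld \cite{drinfeld} and
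Ihara \cite{ihara} showed that its image lies in $\GT$, the group of
automorphisms $x\mapsto x^\lambda$, $y\mapsto f^{-1}y^\lambda f$ of the free
profinite group on $x$ and $y$ that satisfy the symmetry, hexagon and pentagon
relations. The central problem is whether the image is all of $\GT$. Its
$\ell$-adic Lie algebra form has been solved. Hain and Matsumoto
\cite{hain-matsumoto} proved that the Galois Lie algebra is generated by one
element in each odd degree $\ge 3$, Brown \cite{brown} proved that it is free on
them, and it has recently been shown to be the whole Grothendieck--Teichm\"uller
Lie algebra \cite{openai,willwacher}.

The profinite problem is open. The Galois group acts on the fundamental group of
every variety over $\Q$, compatibly with every morphism, and Pop \cite{pop} has
shown that this property characterizes it. So the problem is to find out how
much of algebraic geometry $\GT$ acts on. Our results say that it acts on all of
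linear geometry, as long as the coefficients can be expressed by radicals.

For a field $K$, a {\it $K$-complement} is the complement $X$ in a projective
space of a non-empty finite set of hyperplanes, each defined over $K$. A {\it
linear map} $X\to X'$ is a morphism induced by a $K$-linear map of the ambient
vector spaces. Affine arrangements and affine maps are included. When
$K\subseteq\C$, let $\Pi(X)$ be the profinite fundamental groupoid of $X(\C)$
with object set $X(K)$.

\begin{bigtheorem}
\label{main}
There are continuous actions of $\GT$ on the groupoids $\Pi(X)$ of all
$\Q$-complements $X$ which fix the objects and have the following properties:
\begin{enumerate}
\item every linear map $X\to X'$ induces an equivariant functor;
\item the subgroup $G_\Q$ acts by the Galois action;
\item the induced outer action on $\pi_1(\Pminus)$ is the one that defines $\GT$.
\end{enumerate}
\end{bigtheorem}

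Let $\Qsol\subset\C$ be the maximal solvable extension of $\Q$.

\begin{bigtheorem}
\label{solvable}
For each $\sigma\in\GT$ there is exactly one way to extend the action of
Theorem~\ref{main} to an automorphism $\sigma$ of $\Qsol$ together with
isomorphisms $\Pi(X)\to\Pi(\sigma X)$, one for each $\Qsol$-complement $X$, that
take the object $x$ to $\sigma x$ and are natural for linear maps. This defines a
continuous action of $\GT$, whose restriction to $G_\Q$ is the Galois action.
\end{bigtheorem}

For a number field $k\subset\Qsol$, let $\GT_k$ be the open subgroup that fixes
$k$ pointwise.

\begin{bigcorollary}
\label{points}
Let $k\subset\Qsol$ be a number field.
\begin{enumerate}
\item For every $n\ge 4$ and every $x\in M_{0,n}(k)$, the action of $G_k$ on
$\pi_1(M_{0,n},x)$ extends canonically to an action of $\GT_k$ that lifts the
standard outer action.
\item Let $X$ be a $k$-complement, $x\in X(k)$, and $(Y,y)\to(X(\C),x)$ a finite
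connected covering. The stabilizer of $(Y,y)$ in $\GT_k$ acts on
$H^\bullet(Y,\Z/n)$ for all $n$, extending the action of its stabilizer in $G_k$.
\end{enumerate}
\end{bigcorollary}

The earlier constructions that we know of concern moduli spaces of curves and
spaces closely tied to them. Drinfeld's action on braid groups was compared with
the Galois action by Ihara and Matsumoto \cite{ihara-matsumoto}. Subgroups of
$\GT$ were made to act in all genera in \cite{hls,nakamura-schneps}, and the whole
group is now known to do so \cite{schneps}. Marin \cite{marin} discusses the case
of complex braid groups. The base points used in this theory have been tangential
points and points with extra symmetry \cite{lochak-schneps}, or else points
presented by a chosen Belyi map, as in the work of Hoshi, Mochizuki and Tsujimura
\cite{hmt}. Kummer cocycles on $\GT$ were introduced by Ihara \cite{ihara:gamma}.
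An arbitrary arrangement has no symmetry, and its topological fundamental group
depends on the arithmetic of its coefficients and not only on its combinatorics
\cite{acgm}.

We do not prove that $G_\Q=\GT$. Pop and Topaz \cite{pop-topaz} recover $G_\Q$
from two-step nilpotent quotients of the fundamental groups of hyperplane
complements, but there the hyperplanes have arbitrary algebraic coefficients. Our
method stops at $\Qsol$, and it does not treat non-linear maps.

The main idea is to replace the arrangement in $\C^n$ cut out by a set of integral
linear forms with the arrangement of subgroups that the same forms cut out in
$E^n$, where $E$ is an elliptic curve. The two agree near the origin, but the
second carries an action of $\SL_2(\Z)$ that is far from homotopically trivial.
Apart from a set of codimension two, its complement is the union of a
``horizontal'' and a ``vertical'' open set, which are exchanged by a quarter turn
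$\Delta$ of $E$. The components of the horizontal set have abelian fundamental
groups, and we let $\sigma=(\lambda,f)$ act on them through $\lambda$. Its action
on the vertical set is then dictated by the image of $\Delta$ under $\sigma$. The
relations that remain to be checked can all be placed on punctured copies of $E$,
where they follow from Drinfeld's action on the braid group on four strings. This
is done in Sections~\ref{torus} and~\ref{elliptic}. The link between that braid
group and the punctured elliptic curve is classical; for its use with $\GT$ see
\cite{minamide-nakamura}. The action of $\SL_2(\Z)$ on coverings of a torus was
used by M\"oller \cite{moller} to obtain relations satisfied by the Galois image.

In Section~\ref{tangent} we recover the linear arrangement from the elliptic one
as the centralizer of a small loop about the origin. The proof of
Theorem~\ref{main} is completed in Section~\ref{proof}. Theorem~\ref{solvable} is
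proved in Section~\ref{radical}. It rests on the observation that if
$\alpha^p\in K$, then an arrangement over $K(\alpha)$ is a component of the fixed
locus of an automorphism of order $p$ of an arrangement over $K$.

Two appendices contain the fixed point lemmas that we need, one for Dehn twists
and one for automorphisms of prime order. Both are variants of known results.
\bigskip

\noindent{\it Conventions.}
All fields have characteristic zero. Unless the word ``discrete'' appears,
fundamental groups, groupoids and paths are profinite, and functors between
groupoids are continuous. We write $\Pi(X,P)$ for the fundamental groupoid of $X$
with object set $P$. Paths are composed from left to right. The discrete braid
group and pure braid group are $B_n$ and $P_n$, and $\Gamma_{0,n+1}$ is the
quotient of $P_n$ by its center. A hat denotes profinite completion.

\section{Preliminaries on Arrangements}
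\label{prelim}

A $K$-complement has the form $X=V_A/\Gm$, where $V$ is a finite dimensional
$K$-vector space, $A$ is a non-empty finite set of non-zero linear forms on $V$,
and the {\it cone} $V_A$ is the locus where none of them vanishes. The orbits of
$\Gm$ give a central element of $\pi_1(V_A)$, the {\it Hopf loop}, and $\pi_1(X)$
is the quotient by it.

We call $V_A$ and $X$ {\it standard} if there are coordinates $z_1,\dots,z_n$ on
$V$ and non-empty finite sets $\Phi_j$ of linear forms in $z_1,\dots,z_{j-1}$ such
that:
\begin{enumerate}
\item the hyperplanes are those defined by the forms $z_j-\phi$, with
$\phi\in\Phi_j$;
\item the difference of two distinct elements of $\Phi_j$ is always proportional
to a form $z_i-\psi$ with $i<j$ and $\psi\in\Phi_i$.
\end{enumerate}
Forgetting $z_n$ then makes $V_A$ a fiber bundle over a standard cone, with a
punctured line as fiber. So a standard complement is aspherical, and its discrete
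fundamental group is an iterated extension of finitely generated free groups. Such
groups are good, and the extensions remain exact after completion
\cite[I, \S2.6]{serre}.

\begin{lemma}
\label{standard}
Let $X$ be a $K$-complement.
\begin{enumerate}
\item Every finite set $P$ of points of $X$, with values in any extension of $K$,
is contained in a standard $K$-complement $X_1\subseteq X$.
\item If $X$ is standard, there is a linear map from $X$ to a complement defined
over $\Q$ that is injective on $\pi_1$ for every complex embedding of $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work with cones and use induction on $n=\dim V$, the case $n=1$ being clear.
For (1), choose $e\in V$ such that no form in $A$ vanishes at $e$, no $p\in P$ is
proportional to $e$, and $\chi(p)\chi'(e)\neq\chi'(p)\chi(e)$ whenever $p\in P$
and $\chi,\chi'\in A$ are not proportional. Scale the forms so that $\chi(e)=1$.
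Their non-zero differences are then forms on $V/Ke$ that vanish nowhere on $P$.
Add one more such form, so that the set is not empty, and apply induction.

For (2), use the map
$$
z\mapsto\big((\phi(z))_{\phi\in\Phi_j},\,z_j\big)_{1\le j\le n}
\in\prod_j\Conf_{|\Phi_j|+1}(\C).
$$
Its last component identifies a fiber of $V_A$ with a fiber of the map of
configuration spaces that forgets the last point. So it is injective on $\pi_1$ by
induction. It takes the Hopf loop to the Hopf loop, and therefore remains
injective after dividing by $\Gm$.
\end{proof}

For an embedding $\rho:K\to\C$, denote by $X_\rho$ the corresponding complex
manifold.

\begin{definition}
Let $\rho_0$ and $\rho_1$ be complex embeddings of $K$. A {\it symmetry}
$\sigma:\rho_0\to\rho_1$ is a family of isomorphisms
$$
\Pi(X_{\rho_0},X(K))\to\Pi(X_{\rho_1},X(K)),
$$
one for each $K$-complement $X$, that are the identity on objects and commute with
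all linear maps.
\end{definition}

\begin{lemma}
\label{extend}
A family as above that is defined only for standard complements, and commutes with
the linear maps between them, extends uniquely to a symmetry.
\end{lemma}

\begin{proof}
Let $P\subset X(K)$ be finite and non-empty, and choose a standard $X_1$ with
$P\subset X_1\subseteq X$. Then $\Pi(X,P)$ is the quotient of $\Pi(X_1,P)$ by the
meridians of the added hyperplanes. This proves uniqueness.

For existence, we may assume that $\dim X>0$. Take a $K$-rational line $D$ through
a point of $P$ that meets the hyperplanes of $X_1$ in distinct points. The kernel
of $\pi_1(X_1)\to\pi_1(X)$ is normally generated by the image of the kernel of
$\pi_1(D\cap X_1)\to\pi_1(D\cap X)$. The latter kernel is respected by $\sigma$,
since $D\cap X_1$ is standard and $D\cap X$ is either standard or simply
connected. So $\sigma$ descends to $\Pi(X,P)$. Given a linear map $g:X\to X'$ and
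a standard $X_1'\subseteq X'$ containing $g(P)$, there is a standard complement
between $P$ and $X_1\cap g^{-1}(X_1')$. It follows that the result is independent
of the choices and commutes with $g$.
\end{proof}

\section{The Punctured Torus}
\label{torus}

\subsection{The braid group on four strings}
Let $s_1,\dots,s_{n-1}$ be the usual generators of $B_n$. An element
$\sigma=(\lambda,f)$ of $\GT$ acts on $\Bhat_n$ by Drinfeld's formula
\begin{equation}
\label{drinfeld}
s_1\mapsto s_1^\lambda,\qquad
s_i\mapsto f(y_i,s_i^2)^{-1}s_i^\lambda f(y_i,s_i^2),
\qquad y_i=s_{i-1}\cdots s_1s_1\cdots s_{i-1}.
\end{equation}
Here $f$ lies in the commutator subgroup. This automorphism raises the generator
of the center to the power $\lambda$. When $\sigma\in G_\Q$, it agrees up to an
inner automorphism with the Galois action on the fundamental group of the variety
of separable monic polynomials of degree $n$ \cite{ihara-matsumoto}.

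To the quartic $T^4+pT^2+qT+r$ associate the resolvent cubic $X^3-3IX-J$, where
$I=p^2+12r$ and $J=72pr-27q^2-2p^3$. This makes the variety of separable quartics
a fiber bundle over the variety of separable cubics. The fibers are the affine
elliptic curves
$$
27q^2=X^3-3IX-J,\qquad X=-2p.
$$
The induced homomorphism $B_4\to B_3$ takes $s_1$ and $s_3$ to $s_1$, and $s_2$ to
$s_2$ (see \cite{gorin-lin}, \cite[\S3]{minamide-nakamura}). Fix a rational quartic
as base point, and let $\cE-\{0\}$ be the fiber through it. Then $\cE$ is an
elliptic curve over $\Q$, and $B_4=F\rtimes B_3$, where $F$ is the discrete
fundamental group of $\cE(\C)-\{0\}$. Set
$$
\Delta=s_1s_2s_1,\qquad a=s_1s_3^{-1},\qquad b=\Delta a\Delta^{-1},\qquad
c=a^{-1}bab^{-1}.
$$
The group $F$ is free on $a$ and $b$, and $B_3$ acts on it by conjugation:
$$
s_1:(a,b)\mapsto(a,ba^{-1}),\qquad s_2:(a,b)\mapsto(ba,b).
$$
It follows that $B_3$ fixes $c$, that $\Delta^2$ takes $a$ to $c^{-1}a^{-1}$, and
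that $\Delta^4$ acts as $w\mapsto c^{-1}wc$.

By Nielsen's theorem, a basis of $F$ is determined up to conjugation by its image
in homology. We may therefore identify the group $E=\cE(\C)$ with $\R^2/\Z^2$ in
such a way that $a$ and $b$ are the horizontal and vertical loops through a point
$\xi=(\epsilon,-\epsilon)$ near $0$. Then $c$ is a small loop about $0$, and $a$
and $c$ generate the fundamental group of a thin horizontal annulus about $0$,
punctured at $0$. Let $H\subset\Fhat$ be the closed subgroup that they generate.

Compose the automorphism (\ref{drinfeld}) of $\Bhat_4$ with conjugation by a
profinite power of $s_1$, to be specified in the next lemma. In the rest of this
section and in Section~\ref{elliptic}, $\sigma$ acts on $\Bhat_4$ in this
modified way.

\begin{lemma}
\label{input}
The automorphism $\sigma$ preserves $\Fhat$ and $\Bhat_3$, and
$$
\sigma(c)=c^\lambda,\qquad \sigma(a)=u^{-1}a^\lambda u\ \text{ for some }u\in H.
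$$
There is a unique choice of the power of $s_1$ for which $\sigma$ acts on
$H_1(\Fhat)=\Zhat^2$ by the matrix $\mathrm{diag}(\lambda,1)$. With this choice we
obtain a continuous action of $\GT$.
\end{lemma}

\begin{proof}
Since $s_1$ centralizes $H$, the first statement need only be checked for
(\ref{drinfeld}). The element $y_3=\Delta^2s_1^{-2}$ normalizes $H$. As $s_1$
commutes with $y_3$ and $s_3$, and $f$ lies in the commutator subgroup,
$$
u:=f(y_3,s_3^2)=f(y_3,a^{-2})\in H
$$
and $\sigma(a)=u^{-1}a^\lambda u$. So $\sigma$ preserves $\Fhat$, which is the
normal closure of $a$. It visibly preserves $\Bhat_3$. Since
$\sigma(\Delta^4)=\Delta^{4\lambda}$ and $\Fhat$ has trivial center,
$\sigma(c)=c^\lambda$. The matrix of $\sigma$ therefore has determinant $\lambda$,
and so is upper triangular with diagonal $(\lambda,1)$. A unique power of the
transvection $s_1$ makes it diagonal. The last assertion follows from this
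uniqueness, since (\ref{drinfeld}) preserves the group of powers of $s_1$.
\end{proof}

\subsection{Torsion points}
Let $\cA$ be the group of automorphisms of $\Fhat$ that take $c$ to a power of
$c$. It receives homomorphisms from $\GT$ and $\Bhat_3$. An element $\alpha$ of
$\cA$ has a matrix $m\in\GL_2(\Zhat)$, which acts on the torsion points of $E$.

Multiplication by $N$ is a covering $E-E[N]\to E-\{0\}$. The points above $\xi$
are the $t+\xi/N$ with $t\in E[N]$. A path between two of them is a pair $(t,w)$
with $w\in\Fhat$, namely the lift of $w$ that starts at $t+\xi/N$. Let $\alpha$
act by
$$
(t,w)\mapsto(mt,\alpha(w)).
$$
This takes the small loop $(t,c)$ to a power of $(mt,c)$. So for each subset $S$
of $E[N]$ we may fill in the other punctures and obtain an isomorphism
$$
\alpha_N:\Pi(E-S,E[N]-S)\to\Pi(E-mS,E[N]-mS).
$$
It depends continuously and multiplicatively on $\alpha$. When $\alpha\in B_3$, it
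is induced by the linear automorphism $m\in\SL_2(\Z)$ of $E$. When $S$ is empty it
depends only on $m$. In this way $\GL_2(\Zhat)$ acts on the paths between torsion
points of $E$, and hence of $E^n$. We make no assertion at this stage about how
$\alpha_N$ depends on $N$.

The {\it horizontal cylinders} of $E-S$ are the components of the complement of
the horizontal circles that meet $S$. Vertical cylinders are defined in the same
way. Note that $\mathrm{diag}(\lambda,1)$ does not change the height of a torsion
point.

\begin{lemma}
\label{cylinder}
Let $\sigma\in\GT$ have matrix $m=\mathrm{diag}(\lambda,1)$, and let
$S\subseteq E[N]$ be non-empty. If $\gamma$ is a path between points of $E[N]$
that lies in a horizontal cylinder of $E-S$, then $\sigma_N(\gamma)$ is the path
in the same cylinder whose class in $E$ is $m\gamma$.
\end{lemma}

\begin{proof}
Let $t\in E[N]$ lie in the cylinder, and let $a_t=(t,a^N)$ be the horizontal loop
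at $t$. Its image is $(mt,u^{-1}a^{N\lambda}u)$. Since $u$ and $a$ belong to $H$,
this loop lies in a thin annulus about the horizontal circle through $mt$, and all
punctures on that circle have been filled in. Hence
$\sigma_N(a_t)=a_{mt}^\lambda$.

If $\gamma$ runs from $t$ to $t'$, it conjugates $a_t$ to $a_{t'}$. So
$\sigma_N(\gamma)$ conjugates $a_{mt}$ to $a_{mt'}$, and differs from a path in
the cylinder by an element of the centralizer of $a_{mt}$. As $a_{mt}$ belongs to
a free basis of $\pi_1(E-mS)$, its centralizer consists of its powers
\cite{herfort-ribes}. Thus $\sigma_N(\gamma)$ lies in the cylinder. A path in the
cylinder is determined by its class in $E$.
\end{proof}

\section{Elliptic Arrangements}
\label{elliptic}

Write points of $E^n$ as pairs $(x,y)$ of points of $(\R/\Z)^n$. Let $A$ be a
finite set of non-zero integral linear forms that spans the dual of $\Q^n$. The
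forms need not be primitive. Set
$$
U=U_A=\{z\in E^n:\chi(z)\neq0\text{ for all }\chi\in A\}.
$$
A {\it morphism} $U_A\to U_{A'}$ is an integer matrix $g$ such that $\chi'\circ g$
divides an element of $A$ for each $\chi'\in A'$. Define open subsets of $U$ by
$$
U^h=\{\chi(y)\neq0\text{ for all }\chi\in A\},\qquad
U^v=\{\chi(x)\neq0\text{ for all }\chi\in A\}.
$$
A point of $U$ is {\it generic} if it is a torsion point of $U^h\cap U^v$. Let
$\Pi(U)$ be the fundamental groupoid on the generic points. Morphisms preserve
$U^h$ and $U^v$.

The group $B_3$ acts on $U$ through $\SL_2(\Z)$ and commutes with morphisms. Since
$\pi_1(U)$ is finitely generated and torsion points have finite orbits, this
extends to a continuous action of $\Bhat_3$ on the fundamental groupoid of $U$ on
all torsion points. The element $\Delta$ acts as a quarter turn, and exchanges
$U^h$ and $U^v$.

A {\it line} is a map $l:E\to E^n$ of the form $l(t)=z+tu$, where $z$ is a torsion
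point and $u\in\Z^n$ is annihilated by no element of $A$. Then $l^{-1}(U)=E-S$ for
a non-empty finite set $S$ of torsion points. The sets $l^{-1}(U^h)$ and
$l^{-1}(U^v)$ are the unions of the horizontal and of the vertical cylinders of
$E-S$. For $m\in\GL_2(\Zhat)$, let $ml$ be the line $t\mapsto mz+tu$. Its set of
punctures is $mS$. If $\beta\in\Bhat_3$ has matrix $m$, then
\begin{equation}
\label{beta}
\beta\circ l_*=(ml)_*\circ\beta_N
\end{equation}
whenever $S\subseteq E[N]$. This is clear for $\beta\in B_3$ and follows in general
by continuity.

\begin{theorem}
\label{elliptic_action}
There is a unique continuous action of $\GT$ on $\Pi(U)$ with the following
property. If $\sigma$ has matrix $m$, if $l$ is a line, and if $\gamma$ is a path
in $l^{-1}(U)$ whose end points have generic images, then
\begin{equation}
\label{line}
\sigma(l_*\gamma)=(ml)_*\sigma_N(\gamma)
\end{equation}
for all sufficiently divisible $N$. The action commutes with morphisms. If
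$\beta\in B_3$, and both $\gamma$ and $\beta\gamma$ belong to $\Pi(U)$, then
$\sigma(\beta\gamma)=\sigma(\beta)(\sigma\gamma)$.
\end{theorem}

\begin{proof}
Every discrete path between generic points is homotopic to a broken path whose
sides have directions $(u,0)$ or $(0,u)$, with $u$ as in the definition of a line.
Its intermediate vertices may be taken to be torsion points that avoid any given
finite set of real hypersurfaces. So the lines generate $\Pi(U)$, which proves
uniqueness.

To prove existence, fix $\sigma$, with matrix $m=\mathrm{diag}(\lambda,1)$. Since
$A$ spans, each component of $U^h$ is the product of $(\R/\Z)^n$ with an open
convex polytope. Its fundamental groupoid embeds in that of $E^n$, and the image
is preserved by $m$. The action of $m$ thus defines a functor $\sigma^h$ from the
groupoid of $U^h$ to $\Pi(U)$. Define a functor on the groupoid of $U^v$ by
$$
\sigma^v=\sigma(\Delta)\circ\sigma^h\circ\Delta^{-1}.
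$$
The matrix of $\sigma(\Delta)$ is $m\Delta m^{-1}$, so both functors act on
objects by $m$.

Lemma~\ref{cylinder} says that (\ref{line}) holds for $\sigma^h$ when $\gamma$
lies in a horizontal cylinder. In $\cA$ we have
$\sigma=\sigma(\Delta)\sigma\Delta^{-1}$. Together with (\ref{beta}), this shows
that (\ref{line}) holds for $\sigma^v$ when $\gamma$ lies in a vertical cylinder.

A path in $U^h\cap U^v$ is a product of segments of lines, each of which lies in
both a horizontal and a vertical cylinder. So $\sigma^h$ and $\sigma^v$ agree on
such paths. By van Kampen's theorem they define a functor $\sigma$ on the discrete
fundamental groupoid of $U^h\cup U^v$.

The walls $\chi=0$ divide $(\R/\Z)^n$ into faces, and the complement of
$U^h\cup U^v$ in $U$ is a union of products $\Sigma\times\Sigma'$ of two faces of
positive codimension. The discrete groupoid of $U$ is therefore obtained from that
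of $U^h\cup U^v$ by killing one meridian of each product
$\Sigma\times\Sigma'\subset U$ of two faces of codimension one. Choose a torsion
point $z$ of such a product and a line $l(t)=z+tu$. The line is transverse to
$\Sigma\times\Sigma'$, so the meridian is the image of the boundary of a small
square about $t=0$. The sides of this square lie alternately in horizontal and
vertical cylinders. By (\ref{line}) for the four sides, $\sigma$ takes the
meridian to the image under $(ml)_*\sigma_N$ of the boundary of the square. This
is trivial, as $0$ is not a puncture of $l$.

So $\sigma$ descends to the discrete groupoid of $U$, and extends by continuity to
$\Pi(U)$. Since the groupoid of $E-S$ is generated by paths in cylinders,
(\ref{line}) holds for all $\gamma$. As $\sigma_N$ depends multiplicatively and
continuously on $\sigma$, and the lines generate, we have a continuous action.

Both $\sigma^h$ and $\sigma^v$ commute with morphisms, and hence so does $\sigma$.
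For the last assertion, write a discrete path $\gamma$ as a product of segments
of lines whose vertices are generic and have generic images under $\beta$. For
each segment the assertion follows from (\ref{beta}) and (\ref{line}). The general
case follows by continuity.
\end{proof}

\section{Passage to the Tangent Space}
\label{tangent}

\subsection{Elliptic models}
Let $V$ be a standard cone over $\Q$. After multiplying each $z_j$ by the $j$th
power of a suitable integer, we may assume that all $\phi\in\Phi_j$ are integral.
Choose positive integers $N_n,\dots,N_1$, in this order, so that for distinct
$\phi,\phi'\in\Phi_j$ the form $N_j(\phi-\phi')$ divides one of the forms
$N_i(z_i-\psi)$ with $i<j$ and $\psi\in\Phi_i$. The forms $N_j(z_j-\phi)$ define an
elliptic arrangement. We call its complement $U$ an {\it elliptic model} of $V$.
Forgetting $z_n$ makes $U$ a fiber bundle over a model of the base of $V$. The
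fiber is $E$ minus the points $\phi(z)+E[N_n]$, $\phi\in\Phi_n$.

Identify the Lie algebra of $E$ with $\C$. The exponential map identifies $V$ and
$U$ near the origin. Regard $\xi$ as a tangential base point at $0$. Scaling by
$\xi$ gives a functor $i$ that takes a path in $V$ from $v$ to $w$ to a path in
$U$ from $\xi v$ to $\xi w$.

\begin{lemma}
\label{centralizer}
The homomorphism $i:\pi_1(V,v)\to\pi_1(U,\xi v)$ is injective, and its image is
the centralizer of the image $h$ of the Hopf loop.
\end{lemma}

\begin{proof}
We use induction on $n$, starting from $n=0$. Let $Y$ be the fiber of $U$ through
$\xi v$. Its punctures lie in small disjoint disks centered at the points of
$E[N_n]$. The fiber of $V$ is identified with the punctured disk $D$ centered at
$0$. The map $\pi_1(D)\to\pi_1(Y)$ is injective, because a finitely generated
subgroup of a free group is a free factor of a subgroup of finite index. So $i$ is
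injective.

Suppose that $g$ commutes with $h$. By induction, after multiplying $g$ by an
element in the image of $i$, we may assume that $g\in\pi_1(Y)$. Along the Hopf
loop each of the disks makes one rigid turn, and the base point turns with $D$. So
$h$ acts on $\pi_1(Y)$ as the product of Dehn twists, all of the same sign, about
the boundaries of the disks. Lemma~\ref{twist} implies that $g\in\pi_1(D)$.
\end{proof}

\subsection{The construction}
\label{construction}
Let $v$ and $w$ be integral points of $V$. For $M$ sufficiently divisible, the
maps $t\mapsto tv$ and $t\mapsto tw$ are morphisms $E-E[M]\to U$, which we also
denote by $v$ and $w$. They take $c$ to the Hopf loop or its inverse. Choose a
path $p$ in $E-E[M]$ from $\xi$ to a generic point. By (\ref{line}) and the
definition of $\sigma_N$, there is a path $p'$ from $\xi$ such that
\begin{equation}
\label{inertia}
\sigma(p^{-1}cp)=p'^{-1}c^\lambda p'.
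\end{equation}
By Lemma~\ref{centralizer} with $n=1$, it is unique up to left multiplication by a
power of $c$.

Let $\gamma$ be a path in $V$ from $v$ to $w$. The path $v(p)^{-1}i(\gamma)w(p)$
belongs to $\Pi(U)$, and conjugates $v(p^{-1}cp)$ to $w(p^{-1}cp)$. As $\sigma$
commutes with $v$ and $w$, its image conjugates $v(p'^{-1}cp')$ to
$w(p'^{-1}cp')$. By Lemma~\ref{centralizer} there is thus a unique path $\gamma'$
in $V$ from $v$ to $w$ such that
\begin{equation}
\label{definition}
\sigma\big(v(p)^{-1}\,i(\gamma)\,w(p)\big)=v(p')^{-1}\,i(\gamma')\,w(p').
\end{equation}
Set $\sigma(\gamma)=\gamma'$.

\begin{proposition}
\label{linear_action}
This rule determines continuous actions of $\GT$ on the groupoids of all
$\Q$-complements, which fix the objects and commute with linear maps.
\end{proposition}

\begin{proof}
The path $\gamma'$ does not depend on $p'$, since the Hopf loop is central. If $p$
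is replaced by $pq$, then $p'$ may be replaced by $p'\sigma(q)$, so $\gamma'$ does
not depend on $p$. It does not depend on $M$, because $\sigma$ commutes with the
inclusions $E-E[MM']\to E-E[M]$. Using one $p$ for several integral points, we see
that $\gamma\mapsto\gamma'$ is a functor. Using $p'$ as the choice of $p$ for a
second element of $\GT$, we see that we have an action. It is continuous since $i$
is a closed embedding.

By (\ref{definition}), the action commutes with every morphism between elliptic
models. If an integer matrix takes $V$ into a standard cone $V'$, then it becomes
a morphism to any given model of $V'$ once the $N_j$ are made more divisible. So
the action is independent of the $N_j$ and commutes with all such matrices. In
particular it commutes with multiplication by positive integers. It therefore
extends uniquely to paths between rational points, commutes with all $\Q$-linear
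maps between standard cones, and is independent of the coordinates.

Two paths in $V$ have the same image in $V/\Gm$ if and only if they differ at each
end by a path in an orbit of $\Gm$. Such paths are preserved by $\sigma$, since
the orbit maps $\Gm\to V$ are linear. So the action descends to standard
complements, and Lemma~\ref{extend} completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{main}}
\label{proof}

It remains to prove assertions (2) and (3).

\subsection{The Galois action}
Let $\tau\in G_\Q$ have image $\sigma$ in $\GT$. Moving $\xi$ near $0$ does not
affect the construction, so we may take it to be a rational tangent vector. By the
theorem of Ihara and Matsumoto, $\tau$ and $\sigma$ differ on $\Bhat_4$ by an inner
automorphism. So there is a $\beta\in\Bhat_3$ such that $\tau$ and $\beta\sigma$
differ on $\Fhat=\pi_1(\cE-\{0\},\xi)$ by an inner automorphism of $\Fhat$. Both
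take $c$ to $c^\lambda$, so this inner automorphism is conjugation by a power of
$c$. We may absorb it into $\beta$ as a power of $\Delta^4$. Thus
$\tau=\beta\sigma$ in $\cA$.

Multiplication by $N$ and the group law of $\cE$ are defined over $\Q$. It follows
that $\tau_N$ is the Galois action on paths between $N$-torsion points. The Galois
action on an elliptic model $U\subset\cE^n$ takes each line to the conjugate line.
Since the lines generate, (\ref{beta}) and (\ref{line}) show that $\tau$ and
$\beta\sigma$ agree on $\Pi(U)$.

Now apply the rule (\ref{inertia}), (\ref{definition}) to $\beta$ and to $\tau$ in
place of $\sigma$. It suffices to show that it gives $\gamma'=\gamma$ for $\beta$,
and $\gamma'=\tau(\gamma)$ for $\tau$.

The group $\SL_2(\R)$ acts on $\C^n=\R^n\otimes\R^2$ and preserves $V$. If
$\beta\in B_3$, a path in $\SL_2(\R)$ from the identity to the matrix of $\beta$
gives a homotopy from $i$ to $\beta\circ i$. So $\gamma'=\gamma$, with $p'$ the
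track of $\xi$ followed by $\beta(p)$. The same conclusion for $\beta\in\Bhat_3$
follows by compactness.

For $\tau$ we take $p'=\tau(p)$, and must show that $i$ is Galois equivariant.
This is the usual property of tangential base points (cf.\ \cite[\S15]{deligne}).
Let $R$ be the ring obtained from $\Q[[z_1,\dots,z_n]]$ by inverting the forms that
define $V$. There are $\Q$-morphisms from $\Spec R$ to $V$ and to $U$, the second
given by the formal exponential of $\cE$. On geometric fundamental groupoids the
first is surjective, and the second is its composite with $i$. The formal curve
$s\mapsto sv$ gives the base point $\xi v$ of $U$. In $V$ it gives the image under
the orbit map of $v$ of the unit tangent vector of $\Gm$ at $0$, and the straight
path from this vector to $1$ is Galois invariant. So $i$ is equivariant. This
proves (2) for standard complements, and Lemma~\ref{extend} gives it in general.

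\subsection{The thrice punctured line}
We use the following theorem of Hoshi, Minamide and Mochizuki
\cite[Cor.~C]{hmm}: if $n\ge5$, then Drinfeld's action and the permutations of the
marked points give an isomorphism
\begin{equation}
\label{hmm}
\GT\times S_n\cong\Out\Ghat_{0,n}.
\end{equation}
Recall also that the outer action of $\GT$ commutes with the maps that forget
marked points.

Let $U\subset E^3$ be defined by the forms $2z_i$ and $z_i\pm z_j$. The group
$W=\{\pm1\}^3$ acts freely on $U$ by morphisms, and $U/W=\Conf_3(\Sigma)$, where
$\Sigma=(E-E[2])/\pm1$ is the plane minus the roots of the resolvent cubic. The
action of $P_3$ on $\Sigma$ factors through $\Gamma_{0,4}$ and realizes it as the
pure mapping class group. Let $Z\subset U$ be the finite set of points
$(\pm t,\pm2t,\pm3t)$, where both coordinates of $t$ are odd multiples of $1/8$.
These points are generic, and $Z$ is preserved by $W$, $P_3$ and $\GT$.

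Fix $z\in Z/W$. By Birman's exact sequence, $\Ghat_{0,7}$ is the group of pairs
$(\beta,\gamma)$, where $\beta\in\Ghat_{0,4}$ and $\gamma$ is a path in
$\Conf_3(\Sigma)$ from $z$ to $\beta z$. By Theorem~\ref{elliptic_action}, the
formula $(\beta,\gamma)\mapsto(\sigma\beta,\sigma\gamma)$ defines an outer
automorphism of this group. Write it as $(\sigma',\pi)$ using (\ref{hmm}). Since
$\sigma$ commutes with the three projections $E^3\to E^2$, the permutation $\pi$
fixes the labels of the three moving points. On the quotient $\Ghat_{0,4}$, the
outer automorphisms $\sigma$ and $\sigma'$ then agree up to a permutation of the
cusps. Hence $\sigma'=\sigma$.

Let $j:\Phat_3\to\pi_1(U)$ be given by the motions of three points in a small disk
in $E-E[2]$, and let $\bar\jmath$ be the resulting map to $\Ghat_{0,7}$. Write
$\sigma_D$ for the restriction of (\ref{drinfeld}) to $\Phat_3$. Formula
(\ref{drinfeld}) for $n=6$ restricts to the same formula for $n=3$, and $\pi$ is
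represented by a homeomorphism that is the identity on the disk. So
$\sigma\circ\bar\jmath$ is conjugate to $\bar\jmath\circ\sigma_D$ in $\Ghat_{0,7}$.
The centralizer of the image of $\bar\jmath$ maps onto $\Ghat_{0,4}$, so they are
conjugate by a path in $U/W$. Thus $\sigma\circ j$ is conjugate by a path in $U$
to $w\circ j\circ\sigma_D$ for some $w\in W$.

If $w\neq\pm1$, then one of the morphisms $z_i-z_k:U\to E-\{0\}$ kills $w\circ j$.
None of them kills $j$, and hence none kills $\sigma\circ j$. So $w=\pm1$.

Let $V'\subset\C^2$ be the cone defined by $z_1$, $z_2$ and $z_1+z_2$, and let
$U'$ be the elliptic model defined by the same forms. Then $\pi_1(V')=\Phat_3$ and
$V'/\Gm=\Pminus$. The morphism $(z_1-z_2,z_2-z_3):U\to U'$ carries both $j$ and
$(-1)\circ j$ to conjugates of $i$. So $\sigma\circ i$ is conjugate to
$i\circ\sigma_D$. By (\ref{definition}) it is also conjugate to $i\circ\sigma$,
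where $\sigma$ now denotes the action on $\pi_1(V')$ of
Paragraph~\ref{construction}. Both $\sigma$ and $\sigma_D$ raise the Hopf loop to
the power $\lambda$. An element of $\pi_1(U')$ that conjugates $i\circ\sigma$ to
$i\circ\sigma_D$ therefore comes from $\pi_1(V')$, by Lemma~\ref{centralizer}. So
$\sigma=\sigma_D$ in $\Out\Phat_3$, and dividing by the center gives (3). \qed

\section{Radical Extensions}
\label{radical}

\subsection{Restriction of scalars}
\label{scalars}
Let $L=K(\alpha)\neq K$, where $\alpha^p\in K$ and $p$ is prime. For a finite
dimensional $L$-vector space $V$, denote the underlying $K$-vector space by $V'$.
Let $e:V\to V'\otimes_KL$ be the inclusion of the summand on which the two actions
of $L$ agree. Since the trace form is non-degenerate, every $L$-linear map
$V\to L^n$ is the composite of $e$ with the scalar extension of a unique
$K$-linear map $V'\to K^n$.

Multiplication by $\alpha$ is an automorphism $M$ of order $p$ of $\P(V')$. For
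each embedding $\rho$ of $K$, its fixed locus in $\P(V')_\rho$ is the disjoint
union of the spaces $e(\P(V))_\eta$, where $\eta$ runs through the embeddings of
$L$ that extend $\rho$.

Given a non-empty finite set $P$ of $L$-points of $\P(V)$, let $\cX$ be the family
of $M$-stable $K$-complements $X\subset\P(V')$ that contain $e(P)$. It is closed
under finite intersections. Every $K$-complement that contains $e(P)$ contains a
member of $\cX$, namely the intersection of its translates under $M$. A {\it
compatible path} is a family of paths, one in each $X_\rho$ with $X\in\cX$, that is
compatible with the inclusions.

\begin{theorem}
\label{radical_step}
Let $\sigma:\rho_0\to\rho_1$ be a symmetry over $K$, and let $\eta_0$ be an
embedding of $L$ that extends $\rho_0$. There is a unique pair consisting of an
embedding $\eta_1$ of $L$ that extends $\rho_1$ and a symmetry $\eta_0\to\eta_1$
that extends $\sigma$.
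\end{theorem}

\begin{proof}
We first extend $\sigma$ to one new base point, then to all $L$-points of
$K$-complements, and finally to $L$-complements.

Take $V=L$. Then $e(\P(V))$ is a single $L$-point $o$, which lies on no
$K$-hyperplane. We claim that there is a unique $\eta_1$, and a unique way to
extend $\sigma$ to the additional object $o_{\eta_0}$ of all $X\in\cX$, that takes
it to $o_{\eta_1}$ and commutes with the inclusions and with $M$.

Choose any $\eta$ extending $\rho_1$. For a given $X$, the extensions that take
$o_{\eta_0}$ to $o_\eta$ form a torsor under $\pi_1(X_{\rho_1},o_\eta)$. By
compactness there is an extension $\tilde\sigma$ that commutes with the inclusions.
Since $\sigma$ commutes with $M$, there is a compatible loop $\gamma$ at $o_\eta$
such that
$$
\tilde\sigma(Mr)=\gamma\cdot M(\tilde\sigma r)
$$
for all paths $r$ from $o_{\eta_0}$ to a $K$-point. Iterating gives
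$\gamma\cdot M\gamma\cdots M^{p-1}\gamma=1$. The other extensions are
$r\mapsto q\cdot\tilde\sigma(r)$, where $q$ is a compatible path from some
$o_{\eta'}$ to $o_\eta$. Such an extension commutes with $M$ if and only if
$\gamma=q^{-1}M(q)$. As the components of the fixed locus are points, the claim
follows from Lemma~\ref{smith}. By uniqueness, the extension also commutes with
multiplication by every element of $L^\times$.

Next let $Z\subset\P^{n-1}$ be a $K$-complement and $z\in Z(L)$. A vector that
represents $z$ is an $L$-linear map $L\to L^n$. So it gives a linear map
$g:X\to Z$ over $K$, for some $X\in\cX$, with $g(o)=z$. Extend $\sigma$ to the
object $z$ by the rule $\sigma(g(r))=g(\sigma r)$, where $r$ is a path from $o$ to
a $K$-point. This is independent of $r$ and $X$, since $\sigma$ commutes with $g$
on $K$-points. It is independent of the vector by the last sentence of the
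previous paragraph. If $z$ is a $K$-point, then $g$ is constant and nothing is
changed. We obtain isomorphisms
$$
\sigma:\Pi(Z_{\eta_0},Z(L))\to\Pi(Z_{\eta_1},Z(L))
$$
that commute with linear maps defined over $K$.

Now let $Y\subset\P(V)$ be a standard $L$-complement. By Lemma~\ref{standard}
there is an $L$-linear map $j$ from $Y$ to a $K$-complement $Z$ that is injective
on $\pi_1$. We claim that $\sigma$ carries the image of $j_*$ for $\eta_0$ into
the image of $j_*$ for $\eta_1$. Let $\gamma$ be a path in $Y_{\eta_0}$ between
$L$-points, and let $\cX$ be the family attached to the set $P$ of its end points.
Write $j=g\circ e$ with $g$ defined over $K$. For all sufficiently small
$X\in\cX$ we have $g(X)\subseteq Z$ and $e^{-1}(X)\subseteq Y$. Lift $\gamma$, by
compactness, to a compatible family of paths in the $e^{-1}(X)$. Its image under
$e$ is a compatible path fixed by $M$, and so is the image of this under $\sigma$.
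By the last assertion of Lemma~\ref{smith}, the latter comes, in each $X$, from a
path in $e^{-1}(X)_{\eta_1}$. Applying $g$ proves the claim.

The same argument applies to $\sigma^{-1}$, so $j_*^{-1}\sigma j_*$ is an
isomorphism between the groupoids of $Y_{\eta_0}$ and $Y_{\eta_1}$. Let
$\phi:Y\to Y'$ be a linear map to another standard $L$-complement, with its map
$j':Y'\to Z'$. Then $(j,j'\phi)$ maps $Y$ to the $K$-complement whose cone is the
product of the cones of $Z$ and $Z'$. It is again injective on $\pi_1$, and the
two projections are defined over $K$. Hence the isomorphism is independent of $j$
and commutes with $\phi$. It extends $\sigma$, since we may take $j$ to be the
identity when $Y$ is defined over $K$. Lemma~\ref{extend} now gives the required
symmetry.

Each of the three steps was forced by compatibility with linear maps, which proves
uniqueness.
\end{proof}

\subsection{Proof of Theorem~\ref{solvable}}
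For $K=\Q$ or $\Qsol$, let $\cS(K)$ be the set of symmetries over $K$ whose source
is the given embedding. We may regard an element as an automorphism $\sigma$ of
$K$ together with natural isomorphisms $\Pi(X)\to\Pi(\sigma X)$. So $\cS(K)$ is a
group. It is profinite, because the fundamental groups are finitely generated and
a complement with a finite set of points has only finitely many conjugates.

The field $\Qsol$ is the union of a tower of fields, starting with $\Q$, in which
each is obtained from the previous one by adjoining a $p$th root for some prime
$p$. By Theorem~\ref{radical_step}, the restriction map $\cS(\Qsol)\to\cS(\Q)$ is
bijective. Being a continuous homomorphism of compact groups, it is an
isomorphism. It is compatible with the Galois actions, and Theorem~\ref{main}
gives a continuous homomorphism $\GT\to\cS(\Q)$ that extends the Galois action.
The result follows. \qed

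\subsection{Proof of Corollary~\ref{points}}
The variety $M_{0,n}$ is the $\Q$-complement of the braid arrangement, and $n-1$
of its $n$ forgetful maps are linear. When $n\ge5$, the outer automorphism by which
$\sigma$ acts therefore has trivial component in $S_n$ under (\ref{hmm}). Its
component in $\GT$ is $\sigma$, by Theorem~\ref{main}(3). Since $\GT_k$ fixes the
object $x$, the first assertion follows.

By Lemma~\ref{standard}, every $k$-complement is covered by finitely many standard
ones. So $X$ has a Zariski hypercovering $X_\bullet$ whose terms are finite
disjoint unions of standard $k$-complements. These are aspherical and have good
fundamental groups. Hence $H^\bullet(Y,\Z/n)$ is computed by the double complex of
continuous cochains of the groupoids $\Pi(X_\bullet)$, with coefficients in the
local system of $\Z/n$-valued functions on the fibers of $Y$. The stabilizer of
$(Y,y)$ acts on these groupoids and on the local system, and therefore on the
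double complex. The same complex computes \'etale cohomology with its Galois
action. \qed

\appendix

\section{Fixed Subgroups of Dehn Twists}

\begin{lemma}
\label{twist}
Let $Y$ be a connected oriented surface, obtained from a closed one by removing
finitely many points. Let $D_0,\dots,D_r$ be disjoint punctured disks, each with
at least one puncture, that together contain all the punctures. Let $\delta$ be
the product of Dehn twists of the same sign about their boundaries. For a base
point in the interior of $D_0$, the subgroup of $\pi_1(Y)$ fixed by $\delta$ is
the image of $\pi_1(D_0)$.
\end{lemma}

\begin{proof}
Suppose that $g$ is fixed, and let $Y'\to Y$ be a finite connected Galois covering.
The preimages of the boundaries are curves $e$ that cut $Y'$ into {\it inner}
pieces, which lie over the disks, and {\it outer} pieces. Orient each $e$ as part
of the boundary of an inner piece. Lift $g$ to a path $g'$ in $Y'$, and let
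$n_e\in\Zhat$ be its intersection number with $e$. It suffices to show that all
$n_e$ vanish. For then the two ends of $g'$ lie in the same inner piece, so that
the image of $g$ in the Galois group comes from $\pi_1(D_0)$.

A power of $\delta$ lifts to a product of powers $k_e>0$ of the twists about the
curves $e$, and this fixes $g'$. The Picard--Lefschetz formula gives
$$
\sum_e k_en_e[e]=0\quad\text{in }H_1(Y',\Zhat).
$$
The relations among the $[e]$ are generated by the boundaries of the compact
pieces, which are the outer ones. So $k_en_e=x_O$ depends only on the outer piece
$O$ adjacent to $e$. Since $g'$ has no end point in $O$,
$$
0=\sum_{e\subset\partial O}n_e=x_O\sum_{e\subset\partial O}1/k_e
$$
in $\Zhat\otimes\Q$. Thus $x_O=0$, and $n_e=0$ for all $e$.
\end{proof}

\section{Smith Theory}

Smith theory was applied to profinite fundamental groups by P\'al \cite{pal}, and
finite subgroups of completions of good groups are treated by Boggi and Zalesskii
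\cite{boggi-zalesskii}. We need a version for a family of spaces that are
aspherical only in the limit. Keep the notation of Paragraph~\ref{scalars}, and
fix an embedding $\rho$ of $K$. For $v\in P$ and an extension $\eta$ of $\rho$,
write $v_\eta$ for the complex point $e(v)_\eta$.

\begin{lemma}
\label{smith}
Let $\gamma$ be a compatible loop at $v_\eta$ with
$\gamma\cdot M\gamma\cdots M^{p-1}\gamma=1$. There is exactly one $\eta'$ for which
there is a compatible path $q$ from $v_{\eta'}$ to $v_\eta$ with
$\gamma=q^{-1}M(q)$. In each $X\in\cX$, any two such paths differ by a loop in
$e^{-1}(X)_{\eta'}$. In particular, an $M$-fixed compatible path between two
points of $e(P)_\eta$ comes, in each $X$, from a path in $e^{-1}(X)_\eta$.
\end{lemma}

\begin{proof}
Consider pairs $(X,N)$, where $X\in\cX$ and $N$ is an open normal subgroup of
$\pi_1(X_\rho,v_\eta)$ that is preserved by $g\mapsto\gamma M(g)\gamma^{-1}$. The
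corresponding covering $Y$ of $X_\rho$ is the space of paths $r$ from $v_\eta$,
modulo $N$. The formula $r\mapsto\gamma M(r)$ defines an action of $C=\Z/p$ on $Y$
that lifts $M$. The spaces $Y$ form a cofiltered system of $C$-manifolds of one
dimension.

Every member of $\cX$ contains a standard complement that contains $e(P)$, and
this in turn contains a member of $\cX$. On a finite covering of a standard
complement, each cohomology class of positive degree with coefficients in $\Fp$
vanishes on a further finite covering. So $\varinjlim H^j(Y,\Fp)=0$ for $j>0$, and
the equivariant cohomology satisfies
$$
\varinjlim H^j_C(Y,\Fp)=H^j(C,\Fp)=\Fp.
$$
When $j>\dim_\R Y$, restriction to the fixed locus gives a natural isomorphism
\cite[Ch.~VII]{bredon}
$$
H^j_C(Y,\Fp)\cong H^j_C(Y^C,\Fp)\cong\bigoplus_i H^i(Y^C,\Fp).
$$
The ring $\varinjlim H^\bullet(Y^C,\Fp)$ is therefore one dimensional. It follows
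that the inverse limit of the finite sets $\pi_0(Y^C)$ is a single point.

This point is a compatible system of components, all lying over the component of
the fixed locus of $M$ indexed by one $\eta'$. Each is a finite covering of
$e^{-1}(X)_{\eta'}$. By compactness they contain a compatible system of points
over $v_{\eta'}$. This is a compatible path $r$ with $\gamma M(r)=r$, and
$q=r^{-1}$ is as required. Conversely, each such $q$ gives a point of
$\varprojlim\pi_0(Y^C)$. So $\eta'$ is unique, and two choices of $q$ differ,
modulo every $N$, by a loop in $e^{-1}(X)_{\eta'}$. The image of the fundamental
group of this space is closed, which proves the second assertion.

For the last assertion, close up the given path by a compatible family of paths
in the $e^{-1}(X)_\eta$. The resulting loop and the trivial loop are two solutions
$q$ for $\gamma=1$.
\end{proof}

\end{document}
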